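# The area distribution of the Poisson polygon

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the law of the area of the typical cell of the isotropic Poisson line tessellation, a problem that goes back to Goudsmit (1945). Its characteristic function is an absolutely convergent sum over the eigenvalues of an explicit one-dimensional Schrödinger operator. This yields every moment in closed form. We also find the exact second-order term of the tail, for which Kovalenko had given two-sided bounds, and the generating function of the number of sides. The results carry over to the cells of planar, and the I-polygons of spatial, isotropic STIT tessellations.

## 1. Introduction and results

Consider a stationary isotropic Poisson line process, normalised so that the mean number of lines hitting a convex body equals its perimeter. The cell intensity is then $\pi$. Let $Z$ be the typical cell, with area $A$, perimeter $S$ and $N$ sides. Thäle, Weiß and Nagel [13] call the law of $A$ "a long-standing open problem in stochastic geometry". It is the obstacle they meet in passing from I-segments to I-polygons.

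**Previous results.**

- Goudsmit [5] found $\mathbb EA=1/\pi$ and $\mathbb EA^2=1/2$. The value $\mathbb EA^3=4\pi/7$ is due to D. G. Kendall; see [10]. I know of no closed form for a higher moment in the literature.
- Miles [10] showed that, given $N=n$, the perimeter is $\Gamma(n-2,1)$-distributed, and that $\mathbb P(N=3)=2-\pi^2/6$. Tanner [12] found $\mathbb P(N=4)$.
- Calka [2] expressed $\mathbb P(N=n)$ and the conditional laws as integrals whose dimension grows with $n$.
- Kanel-Belov et al. [8] derived kinetic equations. They reduce the equation for the perimeter to a Riccati equation, but do not integrate the one for the area.
- Ballani and Stoyan [1] recently fitted mixtures of generalised gamma laws to simulated areas, for lack of a usable formula.
- The leading term of $\log\mathbb P(A>a)$ is known from work on Kendall's conjecture [6, 7]. Kovalenko [9] showed that the next term lies between two different multiples of $a^{1/6}$.

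Our main result is the following.

**Theorem 1 (the law of the area).** *For $t>0$ consider*
$$H_t=\frac12\Big(-\frac{d^2}{dx^2}+x^2-1\Big)+\frac1{(x+it^{-1/2})^2}\qquad\text{on }L^2(\mathbb R),$$
*a bounded perturbation of the harmonic oscillator. Its spectrum consists of real simple eigenvalues $\lambda_n(t)\in(n-1,n)$, $n=0,1,2,\dots$, with $\sum_n(n-\lambda_n(t))<\infty$, and*
$$\boxed{\ \mathbb E\,e^{itA}=1+\frac{t}{2\pi^2}\sum_{n=0}^\infty\big(e^{-2\pi i\lambda_n(t)}-1\big).\ }\tag{1}$$
*Consequently, for $a>0$, as an improper integral,*
$$\mathbb P(A>a)=\frac2{\pi^3}\int_0^\infty\sin(at)\sum_{n=0}^\infty\sin^2\big(\pi\lambda_n(t)\big)\,dt.\tag{2}$$

The eigenvalues are also characterised by the three-term recurrence (13) below.

To state the moment formula, let $q=w^2-2\zeta+\zeta^2$, with $\sqrt q=w$ at $\zeta=0$. Let $\sigma=t^{-1}\sqrt q+\sigma_0+t\sigma_1+\cdots$ be the formal solution of
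$$\sigma^2-\partial_\zeta\sigma=\frac q{t^2}+\frac2{\zeta^2}.\tag{3}$$
Define formal power series $\rho$ and $d$ in $t$ by
$$\rho(w,t)=\operatorname*{Res}_{\zeta=0}\sigma,\qquad d=\rho\big(\sqrt{w^2-2td},\,t\big).$$
We shall see that both are odd in $t$, with coefficients in $w^{-3}\mathbb Q[w^{-1}]$. With $B_{2j}$ the Bernoulli polynomials, let $\mathcal L$ be the $\mathbb C[[t]]$-linear map given by
$$\mathcal L(w^{-m})=\frac1{m-2}+\sum_{j\ge1}\frac{B_{2j}(1/2)}{(2j)!}\,m(m+2)\cdots(m+4j-4)\,t^{2j}.$$

**Theorem 2 (all moments).** *As formal power series,*
$$\sum_{k\ge1}\frac{(it)^k}{k!}\,\mathbb EA^k=\frac1{2\pi^2}\,\mathcal L\big(e^{2\pi i d}-1\big).\tag{4}$$
*Hence $\mathbb EA^k=\sum_{0\le j<k/2}c_{k,j}\,\pi^{k-2-2j}$, where the $c_{k,j}$ are rational, are given by a finite computation, and satisfy $c_{k,0}=2^{k-1}/(3k-2)$. In particular,*
$$\mathbb EA^4=\frac{4\pi^2}5+\frac72,\qquad \mathbb EA^5=\frac{16\pi^3}{13}+\frac{3360\,\pi}{143},\qquad \mathbb EA^6=2\pi^4+\frac{1467\,\pi^2}{14}+\frac{5445}{16}.$$

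**Theorem 3 (the tail).** *Let $\mu$ be the unique positive number for which the lowest eigenvalue of $-\frac{d^2}{dx^2}+\frac14(x^2+\mu)^2-3x$ on $L^2(\mathbb R)$ is zero. As $a\to\infty$,*
$$\log\mathbb P(A>a)=-2\sqrt{\pi a}+\big(2^{2/3}\pi^{5/6}\mu+o(1)\big)a^{1/6}.$$

In this normalisation Kovalenko's bounds have about $0.74$ and $2.26$ in place of $\mu$. A variational estimate, not used below, gives $\mu\approx1.4$.

**Theorem 4 (sides and perimeter).** *Let $D(z,\xi)$ be the trace of the monodromy matrix over $[0,2\pi]$ of the Hill equation*
$$y''+y=\frac{z\,y}{1-i\xi\cos\theta}.$$
*For all $z\in\mathbb C$,*
$$\mathbb Ez^N=z^2+\frac1{2\pi^2}\int_0^\infty\big(D(z,\xi)-2\big)\,\xi\,d\xi,$$
*and the integral converges absolutely.*

By Miles's gamma law, this also gives $\mathbb Ee^{-sS}=\mathbb E(1+s)^{2-N}$.

The area of the zero cell (the Crofton cell) has law $\pi a\,\mathbb P(A\in da)$, so it is determined as well. STIT tessellations are treated in Section 7.

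The proof of Theorem 1 records area by non-commuting translations, a device that is classical for Lévy's stochastic area and for lattice walks. The point here is that the edges of a convex polygon are ordered by direction. An integral over convex polygons is therefore a time-ordered exponential, and by isotropy its generator is constant in a rotating frame.

## 2. Two standard formulas

For integrable translation-invariant $F$, Campbell's theorem gives
$$\mathbb E\int_{Z^n}F(x)\,dx=\frac1\pi\int F(0,x_2,\dots,x_n)\,e^{-S(\operatorname{conv}\{0,x_2,\dots,x_n\})}\,dx_2\cdots dx_n,\tag{5}$$
because the exponential is the probability that the points lie in one cell.

Next, describe an $n$-gon, up to translation, by its counterclockwise edge vectors $l_ju_j$. Here $l_j>0$, $u_j=(\cos\theta_j,\sin\theta_j)$ and $0\le\theta_1<\dots<\theta_n<2\pi$. Put $\Delta_j=\theta_{j+1}-\theta_j$, with $\theta_{n+1}=\theta_1+2\pi$. On $\{N=n\}$ the law of $Z$ is
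$$\frac1\pi\,e^{-\sum l_j}\prod_{j=1}^n\sin\Delta_j\ \delta\Big(\sum l_ju_j\Big)\,d\theta\,dl\tag{6}$$
(compare [2]). The delta function means that any two lengths $l_i,l_j$ may be eliminated, with the factor $|\sin(\theta_i-\theta_j)|^{-1}$.

To see (6), note that by the Mecke formula the $n$-gonal cells have intensity measure $e^{-S}\prod dp_j\,d\theta_j$, where the $p_j$ are the support numbers. If $x$ is the vertex between edges $n$ and $1$, then $dp_n\,dp_1=\sin\Delta_n\,dx$. Successively, $dp_{j+1}=\sin\Delta_j\,dl_j$ for $j\le n-2$.

By (6), for $\gamma<1$,
$$\mathbb E[e^{\gamma S};N=n]\le\frac{(2\pi)^n(1-\gamma)^{2-n}}{\pi\, n!}.$$
Thus
$$\mathbb Ee^{\gamma S+cN}<\infty\qquad(\gamma<1,\ c\in\mathbb R).\tag{7}$$
In particular $A$ has all moments. By (6) and scaling, it has no atoms.

## 3. Proof of Theorem 1

Write $\varphi(t)=\mathbb Ee^{itA}$, $b=t^{-1/2}$ and $V=(x+ib)^{-2}$, so that $H_t=H_0+V$. The normalised Hermite functions satisfy $H_0h_n=nh_n$.

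### Step 1. A series over convex polygons

For a convex body $K$ and $s\in\mathbb C$,
$$e^{sA(K)}=1+\sum_{n\ge1}\frac{s^n}{n!}\int_{K^n}\mathbf 1\{x\text{ in convex position}\}\,e^{sA(\operatorname{conv}x)}\,dx.\tag{8}$$
Indeed, for $s>0$ the $n$th term divided by $e^{sA(K)}$ is the probability that the convex hull of a Poisson process of intensity $s$ in $K$ has $n$ vertices. Both sides are entire in $s$.

For $v\in\mathbb R^2$ put $v_n=v-v_1-\dots-v_{n-1}$ and
$$G_n(v)=\int\mathbf 1\{\arg v_1<\dots<\arg v_n\}\exp\Big(-\sum_j|v_j|+\frac{it}2\sum_{j<k}v_j\wedge v_k\Big)dv_1\cdots dv_{n-1},$$
with arguments taken in $[0,2\pi)$. Thus $G_1(v)=e^{-|v|}$.

Each $G_n$ is continuous by dominated convergence. By symmetry $|G_n|\le G_1^{*n}/n!$, so its supremum and its $L^1$ norm are at most $(2\pi)^n/n!$. Hence $G=\sum_{n\ge1}(it)^nG_n$ is bounded, continuous and integrable.

Up to translation, an unordered set of $n\ge2$ points in convex position is given by its edge vectors, which are ordered by argument and sum to zero. Its area is $\frac12\sum_{j<k}v_j\wedge v_k$, and $dx_2\cdots dx_n/n!$ becomes $dv_1\cdots dv_{n-1}$. Taking $K=Z$ and $s=it$ in (8) and using (5), we obtain
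$$\pi(\varphi(t)-1)=G(0).\tag{9}$$

### Step 2. Summing the series

For $v=(\alpha,\beta)$ let $W(v)=\exp\big(i\sqrt t\,(\alpha x-i\beta\,d/dx)\big)$. These unitary Weyl operators have the following standard properties [4, Ch. 1].

- $W(v_n)\cdots W(v_1)=\exp\big(\frac{it}2\sum_{j<k}v_j\wedge v_k\big)\,W(\sum v_j)$.
- $e^{i\theta H_0}W(l,0)e^{-i\theta H_0}=W(l\cos\theta,l\sin\theta)$.
- $\int g(v)W(v)\,dv$ is Hilbert–Schmidt for $g\in L^1\cap L^2$.
- For $0<r<1$, Mehler's formula gives $\operatorname{Tr}\big(r^{H_0}W(v)\big)=\frac1{1-r}\exp\big(-\frac{t(1+r)}{4(1-r)}|v|^2\big)$.

We have
$$V=-\frac{t}{(1-i\sqrt t\,x)^2}=-t\int_0^\infty e^{-l}\,W(l,0)\,l\,dl.$$
Put $V_\theta=e^{i\theta H_0}Ve^{-i\theta H_0}$. Since $e^{2\pi iH_0}=1$, the Dyson series for the bounded perturbation $V$ reads
$$T:=e^{-2\pi iH_t}-1=\sum_{n\ge1}(-i)^n\!\!\int\limits_{0<\theta_1<\dots<\theta_n<2\pi}\!\!V_{\theta_n}\cdots V_{\theta_1}\,d\theta=\int G(v)W(v)\,dv.$$
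The last equality uses $l\,dl\,d\theta=dv$. In particular, $T$ is Hilbert–Schmidt.

As $r\uparrow1$, the Gaussian in Mehler's formula concentrates at $0$ and its mass tends to $2\pi/t$. By (9),
$$\lim_{r\uparrow1}\sum_nr^n\langle h_n,Th_n\rangle=\frac{2\pi^2}t\,(\varphi(t)-1).\tag{10}$$

### Step 3. Spectral projections

The operator $H_t$ has compact resolvent, and its spectrum lies within distance $\|V\|=t$ of $\{0,1,2,\dots\}$. Fix $\eta\in(0,1)$. Let $\Pi_M$ and $P_M$ be the Riesz projections of $H_t$ and $H_0$ for the half-plane $\operatorname{Re}z<M+\eta$. We claim that, locally uniformly in $t>0$,
$$\|\Pi_M-P_M\|_{\rm HS}\to0\qquad(M\to\infty).\tag{11}$$

Let $R=(z-H_0)^{-1}$ and $B=R^{1/2}VR^{1/2}$, with any diagonal square root. We use $V\in L^1$ and the classical bound $\|h_j\|_\infty\le C(1+j)^{-1/12}$. For $z=M+\eta+iy$ they give
$$\|B\|_{\rm HS}\le C\sum_j\frac{(1+j)^{-1/6}}{|z-j|}\le\frac{C}{(1+|y|)^{1/12}}\sum_j\frac{(1+j)^{-1/6}}{|M+\eta-j|^{11/12}}\le\frac{CM^{-1/12}}{(1+|y|)^{1/12}}.$$
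For large $M$ this vertical line therefore avoids the spectrum. On it,
$$(z-H_t)^{-1}-R=R^{1/2}B(1-B)^{-1}R^{1/2}$$
has Hilbert–Schmidt norm at most $CM^{-1/12}(1+|y|)^{-13/12}$. To the left of the line, the difference is $O(|z|^{-2})$ in operator norm as $|z|\to\infty$. So $2\pi i(\Pi_M-P_M)$ is its integral along the line, which proves (11).

Thus, for large $M$, exactly $M+1$ eigenvalues, counted with algebraic multiplicity, satisfy $\operatorname{Re}z<M+\eta$. Since $T$ is Hilbert–Schmidt, we also get
$$\operatorname{Tr}(T\Pi_M)-\operatorname{Tr}(TP_M)\to0.\tag{12}$$

### Step 4. Location of the eigenvalues

All derivatives of $V$ are bounded, so every eigenfunction $\psi$ is a Schwartz function. For $y=(x+ib)\psi$, the equation $H_t\psi=\lambda\psi$ is equivalent to
$$(x+ib)(H_0-\lambda)y+y'=0.$$
Write $y=\sum y_jh_j$. Then $\lambda$ is an eigenvalue if and only if
$$\sqrt{j+1}\,(j-\lambda+2)\,y_{j+1}+i\sqrt2\,b\,(j-\lambda)\,y_j+\sqrt j\,(j-\lambda-2)\,y_{j-1}=0\qquad(j\ge0)\tag{13}$$
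has a nonzero rapidly decreasing solution.

*No integer is an eigenvalue.* Suppose $\lambda=n\in\mathbb Z$, and put $m=j-n$. Multiply (13) by $(m^3-m)\overline{y_j}$ and sum over $j$. The off-diagonal terms occur in complex conjugate pairs, so the imaginary part gives
$$\sum_jm^2(m^2-1)|y_j|^2=0.$$
Hence $y_j=0$ for $|j-n|\ge2$. For $n\ge0$, the equations with $|j-n|\le1$ become (with $y_{-1}=0$)
$$i\sqrt2\,b\,y_{n+1}=\sqrt{n+1}\,y_n,\qquad i\sqrt2\,b\,y_{n-1}=\sqrt n\,y_n,\qquad \sqrt{n+1}\,y_{n+1}=\sqrt n\,y_{n-1}.$$
They force $(n+1)y_n=ny_n$, and so $y=0$. For $n=-1$ the equation with $j=0$ gives $y_0=0$. For $n\le-2$ nothing remains to prove.

*There is one eigenvalue in each interval.* The map $\psi(x)\mapsto\overline{\psi(-x)}$ shows that the spectrum is invariant under complex conjugation. For $t<1/2$, each disc $|z-n|<1/2$ with $n\ge0$ contains exactly one eigenvalue $\lambda_n(t)$, which is therefore real. As $t\to0$,
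$$\lambda_n(t)=n+\langle h_n,Vh_n\rangle+O(t^2)=n-t+o(t).$$
Since $\lambda_n(t)$ is continuous and never an integer, it lies in $(n-1,n)$ for all $t<1/2$.

Now fix a compact interval of positive values of $t$ containing $1/4$, and take $M$ large. The $M+1$ eigenvalues with $\operatorname{Re}z<M+\eta$ vary continuously with $t$. Consider the set of $t$ for which they lie one in each of $(-1,0),\dots,(M-1,M)$. This set is open, since by symmetry a simple real eigenvalue stays real. It is closed, since integers are never eigenvalues. Hence it is the whole interval, and the spectrum is as stated for all $t>0$.

Finally, $\eta$ was arbitrary in Step 3, so $d_n:=n-\lambda_n(t)\in(0,1)$ tends to $0$ as $n\to\infty$.

### Step 5. Conclusion

By (12), the partial sums of $\sum(e^{2\pi id_n}-1)$ and $\sum\langle h_n,Th_n\rangle$ differ by $o(1)$. The first series therefore also has the Abel sum (10).

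Its imaginary part $\sum\sin2\pi d_n$ has eventually positive terms, so it converges. Thus $\sum d_n<\infty$, the series converges absolutely, and (1) follows.

Taking real parts gives $1-\operatorname{Re}\varphi(t)=\pi^{-2}t\sum\sin^2\pi\lambda_n$. Lévy's inversion formula
$$\mathbb P(A>a)=\frac2\pi\int_0^\infty\big(1-\operatorname{Re}\varphi(t)\big)\frac{\sin at}{t}\,dt$$
now gives (2). ∎

## 4. Proof of Theorem 2

### The formal series

Write $p=\sqrt q$. Equation (3) says that $\sigma_0=q'/(4q)$ and
$$2p\,\sigma_{j+1}=\sigma_j'-\sum_{k=0}^j\sigma_k\sigma_{j-k}+2\zeta^{-2}\,\mathbf 1\{j=0\}\qquad(j\ge0).\tag{14}$$
By induction, $\sigma_j\in p^{-j}\,\mathbb Q[\zeta,\zeta^{-1},p^{-1}]$. Hence $\rho_j:=\operatorname{Res}_0\sigma_j\in w^{-j}\mathbb Q[w^{-1}]$. Direct calculation gives $\rho_1=w^{-3}$.

The part of (3) that is odd in $t$ reads $\sigma_{\rm even}=\frac12(\log\sigma_{\rm odd})'$. The coefficients of $\log(t\sigma_{\rm odd})$ are meromorphic at $0$, so $\rho_j=0$ for even $j$. This proves the stated form of $\rho$, and hence that of $d$.

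### A uniform quantisation rule

We need an all-orders WKB rule in the spirit of Dunham [3], with an error that is summable in $n$.

**Lemma.** *Put $w_n=(1+t(2\lambda_n+1))^{1/2}$. For every $L\ge14$, uniformly in $n\ge0$ as $t\downarrow0$,*
$$d_n=\sum_{j=1}^Lt^j\rho_j(w_n)+O(t^Lw_n^{-3}).$$

*Proof.* Let $t<1/2$. Then $d_n\le t$, so $w=w_n>1$. In the variable $\zeta=1-i\sqrt t\,x$, the eigenfunction satisfies
$$\psi''=U\psi,\qquad U=q/t^2+2/\zeta^2,$$
and it extends holomorphically to $\operatorname{Re}\zeta>0$.

Let $I$ be the segment joining the zeros $\zeta_\pm=1\pm i\sqrt{w^2-1}$ of $q$. The function $p$ is holomorphic off $I$, and $p\sim1-\zeta$ at infinity. Put
$$\Omega=\{\zeta:\ |\operatorname{Re}\zeta-1|<\tfrac12,\ \operatorname{dist}(\zeta,I)>\tfrac14\},\qquad\Omega_\pm=\Omega\cap\{\pm\operatorname{Im}\zeta\ge0\}.$$
All constants below depend only on $L$.

On the $\frac18$-neighbourhood of $\Omega$, the functions $\sigma_0$ and $1/\zeta$ are bounded, and
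$$c(w+|\zeta|)\le|p|^2\le C(w+|\zeta|)^2.$$
Cauchy's estimates and (14) give $\sigma_j,\sigma_j'=O(|p|^{-j})$ on $\Omega$ for $0\le j\le L$.

Let $s=p/t+\sum_{j=0}^Lt^j\sigma_j$. On each of the simply connected sets $\Omega_\pm$ put $Y=\exp(-\int s)$. Then
$$Y''=(U+\varepsilon)Y,\qquad|\varepsilon|\le Ct^L|p|^{-L}.$$

Off $I$, the function $p$ is real only on the real axis, so $\operatorname{Im}p$ and $\operatorname{Im}\zeta$ have opposite signs. Hence $\operatorname{Re}\int p\,d\zeta$ increases along any vertical ray in $\Omega_\pm$ directed away from the real axis. If $\zeta_2$ lies beyond $\zeta_1$ on such a ray and $t$ is small, it follows that
$$\Big|\frac{Y(\zeta_2)}{Y(\zeta_1)}\Big|\le\Big|\frac{p(\zeta_1)}{p(\zeta_2)}\Big|^{1/2}\exp\Big(Ct\int_{\zeta_1}^{\zeta_2}\frac{|d\zeta|}{|p|}\Big)\le C(w+|\zeta_2|).$$
Here the integral is $O(\log(2+w+|\zeta_2|))$, because $2/|p|\le|\zeta-\zeta_+|^{-1}+|\zeta-\zeta_-|^{-1}$.

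Consider the equation, with vertical paths of integration,
$$\chi(\zeta)=1-\int_\zeta^{\zeta\pm i\infty}\int_{\zeta_1}^{\zeta\pm i\infty}\frac{Y(\zeta_2)^2}{Y(\zeta_1)^2}\,\varepsilon(\zeta_2)\chi(\zeta_2)\,d\zeta_2\,d\zeta_1.$$
On bounded holomorphic functions, the integral operator has norm $O(t^Lw^{4-L/2})=O(t^Lw^{-3})$. So there is a solution $\chi=1+O(t^Lw^{-3})$ on $\Omega_\pm$, and $Y\chi$ solves $y''=Uy$.

This solution decays at $1\pm i\infty$, whereas any independent solution grows there. Thus $\psi$ is a nonzero constant multiple of $Y\chi$ on each of $\Omega_+$ and $\Omega_-$. Follow a loop in $\Omega$ once around $I$, counterclockwise. Since $\psi$ is single-valued,
$$\exp\Big(-\oint s\Big)=1+O(t^Lw^{-3}).$$

At infinity, the coefficient of $1/\zeta$ is $-(\lambda_n+\frac12)$ in $p/t$, it is $\frac12$ in $\sigma_0$, and it is $0$ in the other $\sigma_j$. The only finite singularity of $s$ outside $I$ is $\zeta=0$. Therefore
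$$-\frac1{2\pi i}\oint s=\lambda_n+\sum_{j=1}^Lt^j\rho_j(w).$$
This number is within $O(t^Lw^{-3})$ of an integer. It also equals $n+O(t)$, so that integer is $n$. ∎

### Summation

Put $W_n=(1+t(2n+1))^{1/2}$, so that $w_n^2=W_n^2-2td_n$. Start from $d_n=O(t)$ and substitute repeatedly into the lemma. For every $k$, this shows that $d_n$ equals the series $d(W_n,t)$ truncated after $t^k$, up to an error $O(t^{k+1}W_n^{-3})$.

For $m\ge3$, the Euler–Maclaurin midpoint formula for $(1+2x)^{-m/2}$ shows that $t\sum_nW_n^{-m}$ has the asymptotic expansion $\mathcal L(w^{-m})$. Inserting these expansions into (1) shows that the right side of (4) is the asymptotic expansion of $\varphi(t)-1$. Since $A$ has all moments, this expansion is the Taylor series, and (4) is proved.

The form of $\mathbb EA^k$ follows because $d=tw^{-3}+\cdots$ is odd in $t$ and $\mathcal L$ preserves parity.

### The first six moments

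Modulo exact derivatives, $\sigma_{\rm odd}$ has the usual WKB form
$$U^{1/2}+\frac{U''}{48U^{3/2}}+\frac{U''''}{768U^{5/2}}-\frac{7U''^2}{1536U^{7/2}}+\cdots.$$
Discarding also the terms that are regular at $0$, we get
$$\sigma_3\equiv-\frac1{4\zeta^4p^3}-\frac1{8\zeta^2p^5},\qquad\sigma_5\equiv\frac1{16\zeta^6p^5}+\frac3{32\zeta^4p^7}+\frac{49}{384\zeta^2p^9}.$$
Thus
$$\rho_3=\frac5{4w^7}-\frac{35}{8w^9},\qquad\rho_5=\frac{21}{32w^{11}}-\frac{231}{32w^{13}}+\frac{3003}{128w^{15}},$$
and
$$d=\frac t{w^3}+t^3\Big(\frac5{4w^7}+\frac3{w^8}-\frac{35}{8w^9}\Big)+t^5\Big(\frac{21}{32w^{11}}+\frac{25}{2w^{12}}+\frac{297}{32w^{13}}-\frac{105}{2w^{14}}+\frac{3003}{128w^{15}}\Big)+\cdots.$$
Now use $\mathcal L(w^{-m})=\frac1{m-2}-\frac m{24}t^2+\frac{7m(m+2)(m+4)}{5760}t^4+\cdots$. Modulo $t^7$,
$$\mathcal Ld=t,\qquad\mathcal Ld^2=\frac{t^2}4-\frac{7t^4}{48}+\frac{121t^6}{256},\qquad\mathcal Ld^3=\frac{t^3}7-\frac{42t^5}{143},$$
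$$\mathcal Ld^4=\frac{t^4}{10}-\frac{489t^6}{1120},\qquad\mathcal Ld^5=\frac{t^5}{13},\qquad\mathcal Ld^6=\frac{t^6}{16}.$$
Formula (4) returns the classical values $1/\pi$, $1/2$ and $4\pi/7$, followed by the three values in the theorem. ∎

## 5. Proof of Theorem 3

Write $a=\pi r^2$ and $\tau_r=2\pi(r/2)^{1/3}$. We must show that
$$\log\mathbb P(A>\pi r^2)=-2\pi r+(\mu+o(1))\,\tau_r.$$

### A Markov chain

The lowest eigenvalue in Theorem 3 is continuous and strictly increasing in $\mu\ge0$, and it tends to infinity. It is negative at $\mu=0$, as one sees by testing with the square root of the normal density of mean $1$ and variance $1/3$. So $\mu$ exists and is unique. Let $\psi>0$ be the corresponding ground state, which is a Schwartz function.

Put
$$\Phi=\frac{x^3}3+\mu x,\qquad f=e^{-\Phi/2}\psi,\qquad g=e^{\Phi/2}\psi,\qquad F(x)=\int_x^\infty f.$$
The equation for $\psi$ becomes $g''-\Phi'g'+\Phi''g=0$. Differentiating gives $(e^{-\Phi}g'')'=-2f$, and so $g''=2e^\Phi F$. Integrating twice from $-\infty$ yields
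$$\int\omega(x,y)F(y)\,dy=f(x),\qquad\text{where }\ \omega(x,y)=2(x-y)_+\,e^{\Phi(y)-\Phi(x)}.$$
Since $\omega(x,y)=\omega(-y,-x)$, we also have $\int F(-x)\,\omega(x,y)\,dx=f(-y)$. Hence the densities
$$m_n=c\,F(-x_1)\,F(y_n)\prod_{j=1}^n\omega(x_j,y_j)\prod_{j=1}^{n-1}\mathbf 1\{x_{j+1}>y_j\}\tag{15}$$
are consistent when either the first or the last pair is integrated out.

Both $x_j$ and $-y_j$ have marginal density $cF(-x)f(x)\le c\|\psi\|_1\psi(x)$. So, for a suitable $c$, (15) defines a stationary Markov chain $(x_j,y_j)$ with all moments finite. It is ergodic, because the transition density from $x_j$ to $x_{j+1}$ is everywhere positive.

### Sawtooth coordinates

For rotation-invariant events we may fix $\theta_1=0$ in (6). The law on $\{N=n\}$ becomes $\frac2ne^{-S}\nu_n$, where
$$\nu_n=\prod\sin\Delta_j\ \delta\Big(\sum l_ju_j\Big)\,d\Delta\,dl,\qquad d\Delta=d\Delta_1\cdots d\Delta_{n-1}.$$

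For any configuration $(\Delta,l)$, closed or not, put $R=\sum l_j/2\pi$. Let $X$ be a $2\pi$-periodic function with slope $-R$ and upward jumps $l_j$ at $\theta_j$. It is determined by the configuration and by its mean $\bar X$. Its first Fourier coefficient satisfies $|\sum l_ju_j|=2\pi|\hat X(1)|$.

For a closed polygon, the support function $h$, rotated by a right angle, satisfies $h''+h=R+X'$. Therefore $A=\frac12\int(h^2-h'^2)$ gives
$$A=\pi R^2-\frac Q2,\qquad Q=2\pi\sum_{|m|\ge2}\frac{m^2}{m^2-1}|\hat X(m)|^2.\tag{16}$$

Put $\alpha=(2/R)^{1/3}$, $x_j=X(\theta_j+)/(R\alpha)$ and $y_j=X(\theta_{j+1}-)/(R\alpha)$. Then $\Delta_j=\alpha(x_j-y_j)$, and
$$\sum_j(x_j-y_j)=\tau_R,\qquad J:=\frac1{2R}\int_0^{2\pi}X^2=\sum_j\frac{x_j^3-y_j^3}3.$$
The map $(\Delta,l,\bar X)\mapsto(x,y)$ is a bijection onto the set where $x_j>y_j$ and $x_{j+1}>y_j$ for all $j$ modulo $n$.

In the unscaled variables $R\alpha\cdot(x,y)$, Lebesgue measure is $R^{n-1}d\Delta\,dl\,d\bar X$. The factor $R\alpha$ is homogeneous of degree $2$ in $(x,y)$, so the rescaling has Jacobian $3(R\alpha)^{2n}$. Since $R\alpha^3=2$, we obtain
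$$e^{-J}\prod\Delta_j\ d\Delta\,dl\,d\bar X=3R\,e^{\mu\tau_R}\prod\omega(x_j,y_j)\,dx\,dy.\tag{17}$$

### Upper bound

Fix $\epsilon\in(0,1)$. By (7), the event that $N>r$ or $R>(1+\epsilon)r$ has probability $O(e^{-2\pi r})$. Consider the remaining polygons with $A>\pi r^2$. By (16), they satisfy $R>r$ and $Q/2<2\pi R(R-r)$. Choosing $\bar X=0$, we get
$$S\ge2\pi r+\frac Q{2R}\ge2\pi r+J.$$
It therefore suffices to bound $\int e^{-J}d\nu_n$ over these polygons. We remove the closure condition and the condition $\bar X=0$ in turn.

First,
$$\frac{S^2}{16\pi}\le A\le\frac{S^2}4\max_{i,j}|\sin(\theta_i-\theta_j)|,$$
so the maximum is at least $1/(4\pi)$. Increase the two lengths of a maximising pair by arbitrary amounts in $[0,1]$. For fixed angles this operation is injective, and it replaces $\delta(\sum l_ju_j)\,dl$ by a measure bounded by $4\pi\,dl$.

Second, $n\le r$ implies that some jump is at least $2\pi$, so the mean-zero sawtooth leaves $[-1,1]$. Hence $X$ takes both signs for all $\bar X\in[0,1]$, or for all $\bar X\in[-1,0]$. Integrate over that interval. Almost surely $X$ then jumps across zero. At the cost of a factor $n$, we relabel cyclically so that $x_1>0>y_n$.

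These operations change $X$ and $R$ by $O(1)$. They change $J$ by $O(1)$, because initially $\int X^2\le Q\le2\pi R^2$.

On $\{x_1>0>y_n\}$ we have $F(-x_1)F(y_n)\ge F(0)^2$, so $\prod\omega\le Cm_n$. Using $\sin\Delta\le\Delta$ and (17), and summing over $n\le r$, we find
$$\mathbb P(A>\pi r^2)\le C_\epsilon\, r^3\exp\big(-2\pi r+\mu\,\tau_{(1+\epsilon)r+1}\big).$$
Since $\epsilon$ is arbitrary, the upper bound follows.

### Lower bound

Take $n=\lfloor\tau_r/\mathbb E(x_1-y_1)\rfloor$ and sample $(x,y)$ from $m_n$.

The event $\{0<x_1<1,\ -1<y_n<0\}$ has probability bounded away from zero. Indeed, by stationarity this holds for $\{0<x_1<1,\ |y_{n-1}|\le M\}$ when $M$ is large, and $\mathbb P(-1<y_n<0\mid y_{n-1})$ is positive and continuous in $y_{n-1}$.

On this event $(x,y)$ defines a sawtooth $X$. The ergodic theorem gives, in probability,
$$R/r\to1,\qquad\max_j\Delta_j\to0,\qquad J=O(n),\qquad\hat X(m)=o(R\alpha)\ \text{ for each }m\ne0.\tag{18}$$
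For the last assertion, note that the primitive of $X/(R\alpha)$ takes the value $\frac\alpha2\sum_{j\le k}(x_j^2-y_j^2)$ at the point $\alpha\sum_{j\le k}(x_j-y_j)$. It therefore converges uniformly to a linear function.

By a diagonal argument, (18) holds uniformly on subsets $\mathcal G_n$ of our event whose probabilities stay bounded away from zero. On $\mathcal G_n$ we have $F(-x_1)F(y_n)\le F(-1)^2$. So (15) and (17) give
$$\int_{\mathcal G_n}e^{-J}\prod\Delta_j\ d\Delta\,dl\,d\bar X\ge e^{\mu\tau_r+o(n)}.\tag{19}$$

We now close these configurations. By (18), for some $j$ we can write $-\sum l_ku_k=su_j+s'u_{j+1}$, with $s,s'\ge0$ and $s+s'=o(R\alpha)$. Add $s$ and $s'$ to $l_j$ and $l_{j+1}$. This gives a closed polygon with $R\sim r$, and it changes $X$ by $o(R\alpha)$ uniformly.

Since $R\alpha^2\asymp n$, (16) and (18) show that this polygon satisfies $Q/(2R)\le J+o(n)$. Let $S_0$ be the perimeter of its homothetic copy of area $\pi r^2$. Then
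$$2\pi r\le S_0=2\pi r\Big(1-\frac Q{2\pi R^2}\Big)^{-1/2}\le2\pi r+J+o(n).$$

There are $n$ choices of $j$, and $(s,s',\bar X)$ ranges over a set of volume $O(r^3)=e^{o(n)}$. The Jacobian factor $1/\sin\Delta_j$ in $\nu_n$ is at least $1$. Also $\prod\sin\Delta_k=e^{o(n)}\prod\Delta_k$. Thus (19) implies
$$\int_{\{S\le2\pi r(1+o(1))\}}e^{-S_0}\,d\nu_n\ge e^{-2\pi r+\mu\tau_r+o(n)}.\tag{20}$$

By homogeneity, $d\nu_n=S^{n-3}dS\,d\bar\nu_n$ for a measure $\bar\nu_n$ on shapes, and $S_0$ depends only on the shape. The left side of (20) is therefore at most $e^{o(n)}(2\pi r)^{n-3}\int e^{-S_0}d\bar\nu_n$. On the other hand,
$$\mathbb P(A>\pi r^2)\ge\frac2n\int\!\!\int_{S_0}^\infty S^{n-3}e^{-S}\,dS\,d\bar\nu_n\ge\frac2n(2\pi r)^{n-3}\int e^{-S_0}\,d\bar\nu_n.$$
Together with (20), this is the lower bound. ∎

## 6. Proof of Theorem 4

Expanding the monodromy matrix in $z$ by variation of constants gives
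$$D(z,\xi)-2=\sum_{n\ge2}z^n\int_{0<\theta_1<\dots<\theta_n<2\pi}\ \prod_{j=1}^n\frac{\sin\Delta_j}{1-i\xi\cos\theta_j}\,d\theta.\tag{21}$$
The term with $n=1$ vanishes because $\sin2\pi=0$.

Let $\kappa_n$ be the density of the image of the signed measure $e^{-\sum l_j}\prod\sin\Delta_j\,d\theta\,dl$ under the map $(\theta,l)\mapsto\sum l_ju_j$. It is radial, and the coefficient of $z^n$ in (21) is its Fourier transform at radius $\xi$. Eliminating $l_{n-1}$ and $l_n$ cancels one sine, so $|\kappa_n|\le(2\pi)^n/n!$. The same bound holds for $\|\kappa_n\|_1$.

For $n\ge3$ and pairwise non-parallel directions, the eliminated lengths are non-constant affine functions of $l_1$. Dominated convergence then shows that $\kappa_n$ is continuous. By (6), $\kappa_n(0)=\pi\,\mathbb P(N=n)$.

For $n=2$, two directions at angle $\beta\in(0,\pi)$ have weight $-\sin^2\beta$. Near $0$, their density tends to $1/\sin\beta$ on the cone they span. Hence
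$$\lim_{v\to0}\kappa_2(v)=-\int_0^\pi\beta\sin\beta\,d\beta=-\pi.$$

So $\sum z^n\kappa_n(v)\to\pi(\mathbb Ez^N-z^2)$ as $v\to0$. The theorem follows by Fourier inversion once we know that $D-2=O(\xi^{-3})$.

The poles of the Hill equation are at $\frac\pi2+i\operatorname{arsinh}\xi^{-1}$ and $\frac{3\pi}2-i\operatorname{arsinh}\xi^{-1}$, modulo $2\pi$. We may therefore deform $[0,2\pi]$ to the path $\theta-i\sin\theta$, on which the cosine does not vanish. Along this path, the terms of (21) with $n\ge3$ contribute $O(\xi^{-3})$. The coefficient of $\xi^{-2}$ in the term with $n=2$ is a multiple of
$$\iint\frac{\sin^2(\theta-\theta')}{\cos\theta\cos\theta'}\,d\theta\,d\theta'.$$
After expanding the numerator, every term contains a factor $\int\cos\theta\,d\theta$ or $\int\sin\theta\,d\theta$, and both are zero. ∎

## 7. STIT tessellations

The typical cell of a planar STIT tessellation has the law of the typical cell of the corresponding Poisson line tessellation; see [13, §2.3]. In the isotropic case, Theorems 1–4 therefore apply to it after scaling.

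Now let $Y(t)$ be the isotropic STIT tessellation of $\mathbb R^3$ with surface density $t$. Schreiber and Thäle [11] showed that the law of its typical I-polygon is a mixture of the laws of the typical facets of Poisson plane tessellations. The mixing variable is the surface density $s\in(0,t)$, and the mixing density is $3s^2/t^3$.

By the Mecke formula, such a facet is the typical cell of the line process induced on a plane. In that process, the mean number of lines hitting a planar convex set is $s/4$ times its perimeter. This gives the following.

**Corollary.** *Let $\beta$ have density $3s^2/t^3$ on $(0,t)$ and be independent of $Z$. Up to congruence, the typical I-polygon of $Y(t)$ has the law of $4Z/\beta$. Its number of corners has the generating function of Theorem 4, and its area $A_I$ satisfies*
$$\mathbb P(A_I>a)=\int_0^13u^2\,\mathbb P\Big(A>\frac{a\,t^2u^2}{16}\Big)\,du,$$
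*where the probability on the right is given by (2).*

This supplies the area law that was missing in [13]. The number of tessellation vertices inside an I-polygon depends also on its shape and is not treated here.
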